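\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ce}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\priv}{\backslash}
\newcommand{\pd}{\textnormal{\small PD}}
\newcommand{\sign}{\textnormal{sign}}
\newcommand{\cqfd}{\hfill $\square$\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Symplectic polarizations of unbounded degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the degree in Donaldson's theorem on symplectic hypersurfaces has no universal bound, in dimensions $4$ and $6$. In dimension $4$ it stays unbounded when $[\om]^2$ and $K\cdot[\om]$ are fixed, so the symplectic analogue of the Koll\'ar--Matsusaka theorem is false. The same examples force singular polarizations to produce either many ellipsoids or very thin ones.
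\end{abstract}

\section{Introduction.}
Let $(M^{2d},\om)$ be a closed symplectic manifold whose class $[\om]$ is integral. A {\it polarization of degree $k$} is a closed symplectic hypersurface, connected or not, which is Poincar\'e dual to $k[\om]$. By Donaldson's theorem \cite{donaldson}, polarizations exist for all large $k$, and their degree governs the quantitative results drawn from them. In dimension four, a polarization of degree $k$ gives a disc bundle of full volume with fibres of area $1/k$ \cite{biran2}, a full packing by the ellipsoid $\ce(k[\om]^2,1/k)$ \cite{op1}, and a bound on the number of balls from which packing stability holds \cite{biran1}. Iterated polarizations play the same role in higher dimensions \cite{buhi}, and the singular polarizations of Opshtein \cite{op2} play it for irrational four-manifolds (see \cite{bho}, and \cite{edtmair} for a different approach).

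Donaldson's value of $k$ depends on the geometry of an auxiliary metric. Algebraic geometry suggests that this dependence is an artefact of the proof. Indeed, Koll\'ar and Matsusaka \cite{koma} proved that if $L$ is an ample line bundle on a projective manifold of dimension $d$, then $kL$ is very ample as soon as $k$ exceeds a number depending only on $d$, $L^d$ and $K\cdot L^{d-1}$. Explicit degrees are also available for minimal symplectic four-manifolds with $b^+=1$, by Seiberg--Witten theory \cite{liliu}. To our knowledge, it was not even excluded that a single degree, depending only on the dimension, works for all integral symplectic manifolds. We prove that both statements fail.

\begin{thm}\label{main}
For every even integer $t\geq 2$ there is a closed connected symplectic four-manifold $(M_t,\om)$, with $[\om]$ integral and
$$
[\om]^2=2,\qquad K\cdot[\om]=4,
$$
all of whose polarizations have degree at least $t-1$. It is a surface bundle over the surface of genus $2$, with fibres of genus $t^2+2$.
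\end{thm}

Singular polarizations were designed to avoid large degrees, so one may hope that they behave better. Recall that a singular polarization of a four-manifold consists of embedded symplectic curves $S_1,\dots,S_N$, any two of which intersect positively, and of weights $a_i>0$ with $[\om]=\sum a_i\pd(S_i)$. The ellipsoids attached to it in \cite{op2} are the $\ce(A_i,a_i)$, where $A_i$ is the area of $S_i$.

\begin{thm}\label{singular}
Every singular polarization of $(M_t,\om)$ satisfies
$$
\sum_{i=1}^N A_i\geq 2(t-1)\qquad\text{and}\qquad N\cdot\max_i\frac{A_i}{a_i}\geq 2(t-1)^2.
$$
\end{thm}

Since $b_2(M_t)\leq 8t^2+18$, the bound $N\leq b_2$ of \cite{op2} has the right order of magnitude for singular polarizations whose ratios $A_i/a_i$ stay bounded. The degree is also unbounded in dimension six, where the obstruction comes from gauge theory on the hypersurface.

\begin{thm}\label{six}
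For every $k$ there is a closed connected symplectic six-manifold, with integral symplectic class, which has no polarization of degree at most $k$.
\end{thm}

In arbitrary dimension, we obtain the corresponding result for the iterated polarizations used in \cite{buhi}.

\begin{thm}\label{flags}
For every $d\geq 2$ and every even $t\geq 2$ there is a closed connected symplectic manifold $(P^{2d},\om)$, with $[\om]$ integral, $[\om]^d=d!$ and $K\cdot[\om]^{d-1}=4\,(d-1)!$, which has the following property. If $P=H_0\supset H_1\supset\dots\supset H_{d-1}$, and $H_i$ is a polarization of degree $k_i$ of $H_{i-1}$, then
$$
k_1+\dots+k_{d-1}\geq \frac{2(t-1)}{d}.
$$
\end{thm}

Let us say where these results stop. A universal degree would have given a universal lower bound for the Gromov width of integral symplectic manifolds, which is a weak form of Biran's conjecture that this width is at least $1$ \cite{biran3}. Our theorems close this route, but they do not decide the conjecture: we do not compute the width of $M_t$. They also leave open the simply connected case, since all our examples are aspherical, and the case of a single hypersurface in dimensions at least $8$.

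The tools are classical. We turn a Lagrangian surface into a symplectic one as Gompf does in \cite{gompf}, and we inflate along it following Lalonde and McDuff \cite{lamc}. This surface is the diagonal of a product of hyperbolic surfaces. Its neighbourhood is related to McDuff's examples in \cite{mcduff}, and sections with such a large self-intersection are studied in \cite{bkm}. We use Luttinger surgery \cite{luttinger} in the form given in \cite{adk}. Surgeries on product tori in a product of two surfaces of genus $2$ appear, for another purpose, in \cite{fps}. Other obstructions to representing a class by a symplectic surface are due to Hamilton \cite{hamilton}. Our contribution is to combine these tools so that an inequality which holds on projective surfaces fails for an {\it integral} class of fixed volume.

Section \ref{easy} explains the obstruction and gives first examples, whose volume is not controlled. Section \ref{surgery} contains the surgeries that bring it under control, and theorem \ref{main} follows in section \ref{mainsec}. Dimension six is treated in section \ref{sixsec}. Theorems \ref{singular} and \ref{flags} are proved in section \ref{appsec}.

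\paragraph{Notations :}
\begin{itemize}
\item[-] Angles belong to $\R/\Z$, and $\ce(A,a)$ is the ellipsoid whose axes have areas $A$ and $a$.
\item[-] A real cohomology class is integral if its periods are integers. The canonical class is $K=-c_1$. Symplectic manifolds and submanifolds carry their symplectic orientation.
\item[-] $\Sigma$ is a closed oriented surface of genus $h\geq 2$, with an area form $\sigma$ of total area $1$, and $\overline\Sigma=(\Sigma,-\sigma)$.
\item[-] To a map $f:M\to\Sigma$ we attach the class $\beta_f:=(2h-2)f^*[\sigma]$, which is the pull-back of the canonical class of $\Sigma$.
\end{itemize}

\section{An obstruction and two easy examples.}\label{easy}
Kneser's inequality \cite{kneser} states that if a closed connected oriented surface $S$ maps to $\Sigma$ with degree $m\neq 0$, then $-\chi(S)\geq |m|(2h-2)$. We use it as follows.

\begin{lemma}\label{obstruction}
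Let $(M,\om)$ be a closed aspherical symplectic manifold and let $f:M\to\Sigma$ be continuous. Every closed embedded symplectic surface $S\subset M$, connected or not, satisfies $-\chi(S)\geq \beta_f\cdot S$. When $\dim M=4$, this reads
\begin{equation}\label{genus}
S\cdot S\geq(\beta_f-K)\cdot S.
\end{equation}
\end{lemma}
\noindent {\it Proof :} Each component of $S$ has positive area. Since $\pi_2(M)=0$, no component is a sphere. The first inequality therefore holds on the components where $f$ has degree $0$, and it follows from Kneser's inequality on the others. Now add up, and use the adjunction formula $-\chi(S)=S\cdot S+K\cdot S$ to get (\ref{genus}). \cqfd

In dimension four, a symplectic surface dual to $x[\om]$, with $x>0$, can thus only exist if
\begin{equation}\label{degree}
x\,[\om]^2\geq(\beta_f-K)\cdot[\om].
\end{equation}

\subsection{The projective case.}
This paragraph is only a motivation. Suppose that $M$ is an aspherical projective surface, that $\om$ is K\"ahler, and that $f$ is a holomorphic fibration with connected fibres. Then $K-\beta_f$ is the relative canonical class, which is nef. The right-hand side of (\ref{degree}) is non-positive and there is no constraint. We therefore look for a fibration whose relative canonical class has negative symplectic area.

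\subsection{The product case.}
Put $W:=\Sigma\times\overline\Sigma$, with the product form $\om_0=\sigma\oplus(-\sigma)$, and let $f$ be the first projection. Let $e_1$ and $e_2$ be the classes of the two summands of $\om_0$, so that $e_1^2=e_2^2=0$ and $e_1\cdot e_2=1$. Then
$$
K=(2h-2)(e_1+e_2),\qquad \beta_f=(2h-2)e_1.
$$
The diagonal $\Delta$ is Lagrangian. Orient it by the first projection and put $\delta:=\pd(\Delta)$. As $W$ carries the opposite of the orientation of $\Sigma\times\Sigma$,
$$
\delta\cdot e_1=1,\qquad \delta\cdot e_2=-1,\qquad \delta^2=2h-2>0.
$$

\begin{prop}\label{inflation}
Let $t>0$ and let $\mathcal V$ be a neighbourhood of $\Delta$. There is a symplectic form $\om_t$ on $W$, deformation equivalent to $\om_0$ and equal to $\om_0$ outside $\mathcal V$, with $[\om_t]=e_1+e_2+t\delta$. In particular,
\begin{equation}\label{numbers}
[\om_t]^2=2+(2h-2)t^2,\quad K\cdot[\om_t]=4h-4,\quad \beta_f\cdot[\om_t]=(2h-2)(t+1).
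\end{equation}
\end{prop}
\noindent {\it Proof :} The normal bundle $\pi:L\to\Delta$ has degree $2h-2$. Fix a hermitian metric on it, with radius function $r$. Given a positive area form $\nu$ on $\Delta$, put $m:=(2h-2)/\int\nu>0$, and choose a connection form $\alpha$ on the complement of the zero-section with $d\alpha=-m\pi^*\nu$. Let $g\geq 0$ be a non-increasing function on $[0,\infty)$, equal to $1$ near $0$ and with small support. The form
$$
\tau:=-d\big(g(r^2)\alpha\big)=-g'(r^2)\,dr^2\wedge\alpha+m\,g(r^2)\,\pi^*\nu
$$
extends smoothly over the zero-section, where it restricts to $m\nu$. It is closed and has integral $1$ on the fibres. Transported to a tubular neighbourhood of $\Delta$, it represents $\delta$.

We use this construction twice. Take first any $\nu$ and any tubular neighbourhood inside $\mathcal V$. For $0<\eps<t$ small enough, the forms $\om_0+u\tau$ with $0\leq u\leq \eps$ are symplectic, and $\Delta$ is a symplectic surface for $\om_\eps:=\om_0+\eps\tau$.

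Take next $\nu:=\om_{\eps|\Delta}$. The symplectic neighbourhood theorem identifies a neighbourhood of $\Delta$ in $(\mathcal V,\om_\eps)$ with a small disc bundle in $L$, endowed with the form $(1-mr^2)\pi^*\nu+dr^2\wedge\alpha$. Let $\tau'$ be the form constructed as above in this disc bundle. For all $u\geq 0$,
$$
\om_\eps+u\tau'=(1-mr^2+umg)\,\pi^*\nu+(1-ug')\,dr^2\wedge\alpha
$$
is symplectic, since both coefficients are positive. We set $\om_t:=\om_\eps+(t-\eps)\tau'$. The canonical class does not change along a deformation, and (\ref{numbers}) follows. \cqfd

This is already enough to rule out a universal degree. Take $h=2$ and $t=2$, so that $[\om_2]^2=10$ and $(\beta_f-K)\cdot[\om_2]=2$. Consider the finite cover $\rho:W_n\to W$ with group $H_1(W;\Z/n)$. The pull-back of any class of $H^1(W;\Z)$ is divisible by $n$. These classes generate the cohomology ring of $W$, so $n^{-2}\rho^*\om_2$ is an integral symplectic form. Apply (\ref{degree}) to $\rho^*\om_2$ and $f\circ\rho$, with $x=k/n^2$. The degree of $\rho$ appears on both sides, and we find that a polarization of $(W_n,n^{-2}\rho^*\om_2)$ has degree
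$$
k\geq n^2/5.
$$
The volume of these manifolds tends to infinity, however, so they are compatible with a bound of Koll\'ar--Matsusaka type. To keep both $[\om]^2$ and $K\cdot[\om]$ fixed, we will divide $\om_t$ by $n=[\om_t]^2/2$ on a cover whose degree is only $n$.

\section{Surgeries on the product.}\label{surgery}
In this section and the next one, $h=2$, $t\geq 2$ is even, and
$$
n:=t^2+1.
$$
A class $\Theta\in H^1(\,\cdot\,;\Z/n)$ vanishes on the cyclic cover that it defines, and so does every product $\Theta\cup\Xi$. We show that $[\om_t]$ is such a product modulo $n$, up to the duals of three Lagrangian tori. We then remove this error by surgery.

\subsection{Three Lagrangian tori.}
Choose a chain of four simple closed curves $u,a,b,v$ on $\Sigma$. This means that consecutive curves in this list meet transversely in one point, and that all other pairs are disjoint. We use the same letter for a curve and for its class, and we choose the orientations so that
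$$
a\cdot b=a\cdot u=v\cdot b=1.
$$
A regular neighbourhood $\Sigma'$ of $a\cup b$ is a one-holed torus, and so is its complement $\Sigma''$. The classes
$$
p:=u-b,\qquad q:=v-a
$$
are orthogonal to $a$ and $b$, and $p\cdot q=1$. Hence $(p,q)$ is a basis of $H_1(\Sigma'')$, and $(a,b,p,q)$ is a symplectic basis of $H_1(\Sigma)$. A primitive class on a one-holed torus is represented by a simple closed curve. We can therefore choose such curves $w$ in the interior of $\Sigma'$, in the class $a+b$, and $z$ in the interior of $\Sigma''$, in the class $p-q$. Define
$$
T_1:=b\times u,\qquad T_2:=a\times v,\qquad T_3:=z\times w.
$$

\begin{lemma}\label{tori}
The tori $T_1,T_2,T_3\subset W$ are Lagrangian for $\om_0$. They are disjoint from each other and from $\Delta$. Their second factors $u,v,w$ are linearly independent in $H_1(\Sigma)$.
\end{lemma}
\noindent {\it Proof :} A product of curves is Lagrangian. It avoids $\Delta$ when its two factors are disjoint, which is the case here. We have $T_1\cap T_2=\emptyset$ because $u\cap v=\emptyset$, and $T_3$ avoids $T_1$ and $T_2$ because $z$ avoids $a$ and $b$. Finally, the classes $b+p$, $a+q$ and $a+b$ are independent. \cqfd

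From now on, $\om_t$ is given by proposition \ref{inflation}, with $\mathcal V$ so small that $\om_t=\om_0$ near the three tori.

\subsection{The symplectic class modulo $n$.}
\begin{prop}\label{congruence}
There are classes $\Theta,\Xi\in H^1(W;\Z/n)$ such that
$$
\int_B\om_t\equiv\langle\Theta\cup\Xi,B\rangle \pmod n
$$
for every integral $2$-cycle $B$ in $W\priv(T_1\cup T_2\cup T_3)$. Moreover, $\Theta$ maps $H_1(\{*\}\times\Sigma)$ onto $\Z/n$.
\end{prop}
\noindent {\it Proof :} The group $H_2(W;\Z)$ is the direct sum of $H_1(\Sigma)\otimes H_1(\Sigma)$, spanned by the tori $x\times y$, and of the subgroup with basis $\Sigma\times\{*\}$, $\{*\}\times\Sigma$. In this proof both of these surfaces are oriented by $\sigma$. The periods of $\om_t$ are
\begin{equation}\label{periods}
\int_{\Sigma\times\{*\}}\om_t=1-t,\qquad \int_{\{*\}\times\Sigma}\om_t=-1-t,\qquad \int_{x\times y}\om_t=s\;(x\cdot y).
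\end{equation}
Here $s=\pm t$, with a sign that does not depend on $x,y$ and plays no role.

For $c\in H_1(\Sigma)$, let $c^{(1)},c^{(2)}\in H^1(W)$ be the pull-backs of the class $x\mapsto c\cdot x$ by the two projections. The product $c^{(i)}\cup c'^{(i)}$ takes the value $c\cdot c'$ on the $i$-th factor and vanishes on the other generators. The class
$$
c\otimes c':=c^{(1)}\cup c'^{(2)}
$$
vanishes on both factors and takes the value $(c\cdot x)(c'\cdot y)$ on $x\times y$. Up to sign, it is Poincar\'e dual to $c\times c'$. Since $(a,b,p,q)$ is a symplectic basis, the class
$$
\varphi:=a\otimes b-b\otimes a+p\otimes q-q\otimes p
$$
takes the value $x\cdot y$ on $x\times y$. Now put
$$
\psi:=(a+p)\otimes(a+b+q)-(b+q)\otimes(a+b+p).
$$
Expanding both sides shows that
\begin{equation}\label{identity}
\varphi-\psi=b\otimes(b+p)-a\otimes(a+q)-(p-q)\otimes(a+b).
\end{equation}
The three terms on the right are, up to sign, the duals of $T_1$, $T_2$ and $T_3$.

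Modulo $n$ we have $s^2\equiv -1$ and $(1+t)(1-t)\equiv 2$. As $n$ is odd, $1+t$ is invertible. Put $\lambda:=-s(1+t)^{-1}\in\Z/n$ and
\begin{align*}
\Theta&:=\lambda\,(a+p)^{(1)}+(a+b+p)^{(2)},\\
\Xi&:=s\,(b+q)^{(1)}-(1+t)\,(a+b+q)^{(2)}.
\end{align*}
Since $(a+p)\cdot(b+q)=2$, the value of $\Theta\cup\Xi$ on $\Sigma\times\{*\}$ is
$$
2\lambda s\equiv 2(1+t)^{-1}\equiv 1-t.
$$
Since $(a+b+p)\cdot(a+b+q)=1$, its value on $\{*\}\times\Sigma$ is $-1-t$. Its mixed terms add up to $s\psi$, because $-\lambda(1+t)=s$. Comparing with (\ref{periods}), we get
$$
[\om_t]\equiv\Theta\cup\Xi+s(\varphi-\psi)\pmod n.
$$
By (\ref{identity}), the last term vanishes on the cycles that avoid the three tori. The final assertion holds because $a+b+p$ is primitive. \cqfd

\subsection{The twisted bundle.}
We now perform a Luttinger surgery on each $T_j$, in the direction of its second factor. For $\eta>0$ small, a product of two annuli around the factors of $T_j$ has coordinates
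$$
U_j=\{(x_1,y_1,x_2,y_2)\;:\;x_i\in\R/\Z,\ |y_i|<2\eta\},\qquad \om_t=dx_1\wedge dy_1+dx_2\wedge dy_2,
$$
in which $T_j=\{y_1=y_2=0\}$ and $f=(x_1,y_1)$. We take the $U_j$ pairwise disjoint, and we put
$$
U_j^-:=\{|y_1|\leq\eta,\ |y_2|\leq \eta\},\qquad C:=W\priv(U_1^-\cup U_2^-\cup U_3^-).
$$
Let $\zeta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\eta/2]$ and to $1$ on $[\eta/2,\infty)$. On $U_j\priv U_j^-$, define
$$
\Phi_j(x_1,y_1,x_2,y_2):=\left\{\begin{array}{ll}
(x_1,y_1,x_2+n\zeta(y_2),y_2)&\text{if } y_1>0,\\
(x_1,y_1,x_2,y_2)&\text{if } y_1\leq 0.
\end{array}\right.
$$
Near $\{y_1=0\}$ we have $|y_2|>\eta$, so $n\zeta(y_2)$ is an integer and the two formulas agree. Thus $\Phi_j$ is a symplectomorphism of $U_j\priv U_j^-$. Gluing the $U_j$ back to $C$ by the maps $\Phi_j$ gives a closed symplectic manifold $(W',\om')$.

\begin{prop}\label{twisted}
The manifold $(W',\om')$ has the following properties.
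\begin{itemize}
\item[i)] The map $f_{|C}$ extends to a fibre bundle $f':W'\to\Sigma$ with fibre $\Sigma$.
\item[ii)] $[\om']^2=2n$, $\;K\cdot[\om']=4$ and $\beta_{f'}\cdot[\om']=2(t+1)$.
\item[iii)] The class $[\om']$ is integral, and there are $\Theta',\Xi'\in H^1(W';\Z/n)$ such that
$$
\int_B\om'\equiv\langle\Theta'\cup\Xi',B\rangle\pmod n\qquad\text{for all } B\in H_2(W';\Z).
$$
Moreover, $\Theta'$ maps the first homology group of a fibre onto $\Z/n$.
\end{itemize}
\end{prop}
\noindent {\it Proof :} The maps $\Phi_j$ preserve $(x_1,y_1)$, so $f$ induces a submersion $f'$ on the closed manifold $W'$. It is a fibre bundle by Ehresmann's theorem. The fibres over the points outside the three annuli are not modified. This proves i).

The volume is unchanged, and so is the integral of the symplectic form over such a fibre. By (\ref{numbers}), this gives the first and third numbers in ii). For the second one, use the coordinates to trivialize the symplectic bundle $TW$ over the $U_j$. Choose a compatible complex structure and a unitary connection which are standard in these trivializations. The resulting Chern form vanishes on the $U_j$. The differential of $\Phi_j$ is a shear matrix, with off-diagonal entry $n\zeta'(y_2)$ or $0$. Scaling this entry deforms $d\Phi_j$ to the identity through symplectic matrices. Hence $TW'$ is isomorphic to the bundle obtained by gluing $TW_{|C}$ to the trivial bundles over the $U_j$ by the identity matrix. So $c_1(W')$ and $c_1(W)$ are represented by the same form, which vanishes on the $U_j$. Since $\om'=\om_t$ on $C$, we get $K\cdot[\om']=K\cdot[\om_t]=4$.

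For iii), consider the exact sequence with integer coefficients
$$
H_2(C)\longrightarrow H_2(W')\longrightarrow H_2(W',C)\stackrel{\partial}{\longrightarrow} H_1(C)\longrightarrow H_1(W')\longrightarrow 0.
$$
By excision, $H_2(W',C)=\Z^3$ is generated by discs $D_j\subset U_j$ on which $x_1$ and $x_2$ are constant. The map $\Phi_j$ sends the boundary of $D_j$ to a loop which turns $\pm n$ times in the direction $x_2$. The images of $\partial D_1,\partial D_2,\partial D_3$ under $H_1(C)\to H_1(W)$ are therefore
\begin{equation}\label{meridians}
\pm n\,(0,u),\qquad \pm n\,(0,v),\qquad \pm n\,(0,w).
\end{equation}
These classes are independent by lemma \ref{tori}. So $\partial$ is injective, and every class $B\in H_2(W')$ is represented by a cycle in $C$. In particular, the periods of $\om'$ are periods of $\om_t$, hence integers.

The classes (\ref{meridians}) are also divisible by $n$. The restrictions of $\Theta$ and $\Xi$ to $C$ thus vanish on the image of $\partial$, and extend to classes $\Theta',\Xi'\in H^1(W';\Z/n)$. On a cycle of $C$, the products $\Theta'\cup\Xi'$ and $\Theta\cup\Xi$ take the same value, by naturality. Both assertions now follow from proposition \ref{congruence}. \cqfd

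\section{Proof of theorem \ref{main}.}\label{mainsec}
Let $\rho:M_t\to W'$ be the cyclic cover of degree $n$ defined by $\Theta':\pi_1(W')\to\Z/n$, and put
$$
\om:=\frac 1n\,\rho^*\om',\qquad F:=f'\circ\rho.
$$
Since $\Theta'$ is onto on a fibre, $F$ is a fibre bundle with connected fibres. These have Euler characteristic $-2n$, hence genus $n+1=t^2+2$. In particular, $M_t$ is connected and aspherical.

We have $\rho^*\Theta'=0$. For every $B\in H_2(M_t;\Z)$, proposition \ref{twisted} iii) therefore gives
$$
\int_B\rho^*\om'\equiv\langle\Theta'\cup\Xi',\rho_*B\rangle=\langle\rho^*\Theta'\cup\rho^*\Xi',B\rangle=0\pmod n.
$$
So $[\om]$ is integral. Passing to the cover multiplies intersection numbers by $n$, and proposition \ref{twisted} ii) yields
\begin{equation}\label{final}
[\om]^2=2,\qquad K\cdot[\om]=4,\qquad \beta_F\cdot[\om]=2(t+1).
\end{equation}
If $M_t$ has a polarization of degree $k$, then (\ref{degree}) reads $2k\geq 2(t+1)-4$, that is $k\geq t-1$. \cqfd

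The bundle structure also gives $\chi(M_t)=4n$ and $b_1(M_t)\leq 4+2(n+1)$. Hence $b_2(M_t)\leq 8n+10=8t^2+18$, as announced in the introduction.

\section{Polarizations in dimension six.}\label{sixsec}
\subsection{The obstruction.}
Kneser's inequality is now replaced by a theorem of Taubes \cite{taubes} (for $b^+>1$) and Liu \cite{liu} (for $b^+=1$): a closed connected minimal symplectic four-manifold which is not a sphere bundle over a surface satisfies $K^2\geq 0$.

\begin{lemma}\label{obstruction6}
Let $(Y,\Omega)$ be a closed aspherical symplectic six-manifold, and let $x>0$. If $x[\Omega]$ is dual to a closed symplectic hypersurface, then
$$
(K+x[\Omega])^2\cdot[\Omega]\geq 0.
$$
\end{lemma}
\noindent {\it Proof :} Call $H$ the hypersurface. The form $\Omega$ integrates to zero over every sphere, so each component of $H$ is minimal. No component is a sphere bundle over a surface. Indeed, such a bundle has $b^+=1$, and its fibre is a non-zero class of square zero, which cannot be orthogonal to a class of positive square. Hence $K_H^2\geq 0$. By adjunction, $K_H=(K+x[\Omega])_{|H}$, so $K_H^2=x\,(K+x[\Omega])^2\cdot[\Omega]$. \cqfd

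\subsection{Proof of theorem \ref{six}.}
We first construct an aspherical $(Y,\Omega)$ with $K^2\cdot[\Omega]<0$. Kodaira \cite{kodaira} and Atiyah \cite{atiyah} found oriented surface bundles $X\to\Sigma$ of non-zero signature, with base of genus $h\geq 2$ and fibre of genus $\gamma\geq 2$. Reversing the orientation of the base if necessary, we assume that $\sign(X)<0$. Let $\kappa\in H^2(X;\Z)$ be the opposite of the Euler class of the vertical tangent bundle. It takes the value $2\gamma-2$ on a fibre, and
$$
\kappa^2=p_1(X)=3\,\sign(X)<0.
$$
Put $Y:=X\times\overline\Sigma$. This is a surface bundle $\pi:Y\to W=\Sigma\times\overline\Sigma$, and we still write $\kappa$ for the pull-back of $\kappa$ to $Y$. Let $\om_t$ be the form of proposition \ref{inflation}, for the present value of $h$. By Thurston's construction \cite{thurston}, $\kappa$ is represented by a closed form $\xi$ which is positive on the fibres of $\pi$, and
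$$
\Omega:=\pi^*\om_t+\eps\,\xi
$$
is symplectic for all small $\eps>0$. The tangent bundle of $Y$ then splits into the vertical bundle and a symplectic bundle isomorphic to $\pi^*TW$. So $K_Y=\pi^*K_W+\kappa$.

The class $\kappa^2$ comes from the top degree of $X$, and $\om_t$ has integral $t+1$ over $\{*\}\times\overline\Sigma$. Together with (\ref{numbers}), this gives
\begin{align*}
K_Y^2\cdot\pi^*[\om_t]&=2\,\kappa\cdot\pi^*\big(K_W\cup[\om_t]\big)+\kappa^2\cdot\pi^*[\om_t]\\
&=2(2\gamma-2)(4h-4)+3\,\sign(X)\,(t+1).
\end{align*}
Fix an integer $t$ for which this number is negative, and then a rational $\eps$ so small that $K_Y^2\cdot[\Omega]<0$. After rescaling, $[\Omega]$ is integral. There is $x_0>0$ such that
\begin{equation}\label{negative}
(K_Y+x[\Omega])^2\cdot[\Omega]<0\qquad\text{for } 0\leq x\leq x_0.
\end{equation}

It remains to divide $[\Omega]$ on a finite cover. A group is {\it good}, in the sense of Serre, if it has the same cohomology as its profinite completion for all finite coefficient modules. Surface groups are good, and so is every extension of a good group whose kernel is a surface group (see \cite[I.2.6]{serre} and \cite{gjz}). Hence $\pi_1(Y)$ is good. Every class of $H^2(\pi_1(Y);\Z/n)$ is thus pulled back from a finite quotient, and vanishes on a subgroup of finite index.

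As $Y$ is aspherical, we can apply this to the reduction of an integral lift of $[\Omega]$. For every $n\geq 1$, we get a finite connected cover $\rho:Y_n\to Y$ on which $\frac1n\rho^*\Omega$ is integral. A polarization of degree $j$ of $(Y_n,\frac1n\rho^*\Omega)$ is dual to $\frac jn\rho^*[\Omega]$. Inequality (\ref{negative}) persists on the cover, so lemma \ref{obstruction6} forces $j>x_0n$. Taking $n\geq k/x_0$ proves the theorem. \cqfd

\section{Application to ellipsoid packings.}\label{appsec}
We finally turn to the two variants of polarizations that serve to fill manifolds with ellipsoids.

\subsection{Singular polarizations.}
\noindent {\it Proof of theorem \ref{singular} :} Distinct curves $S_i$ intersect positively, so
$$
A_i=[\om]\cdot S_i=\sum_j a_j\,S_j\cdot S_i\geq a_i\,S_i\cdot S_i.
$$
Apply (\ref{genus}) to each $S_i$ and add up. By (\ref{final}),
$$
\sum_i A_i\geq\sum_i a_i\,(\beta_F-K)\cdot S_i=(\beta_F-K)\cdot[\om]=2(t-1).
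$$
On the other hand, $\sum a_iA_i=[\om]^2=2$. With $R:=\max A_i/a_i$, the Cauchy--Schwarz inequality gives
$$
2(t-1)\leq\sum_iA_i\leq\sqrt R\,\sum_i\sqrt{a_iA_i}\leq\sqrt{2NR}.
$$
Hence $NR\geq 2(t-1)^2$. \cqfd

This argument only uses the numbers (\ref{final}), and not the integrality of $[\om]$. The two inequalities therefore persist, up to a small error, for all the irrational symplectic forms close to $\om$.

\subsection{Iterated polarizations.}
\noindent {\it Proof of theorem \ref{flags} :} Let $P$ be the product of $M_t$ with $d-2$ two-tori of area $1$. It is aspherical, and its product form, still denoted $\om$, is integral. Let $\beta$ be the pull-back of $\beta_F$ to $P$. Expanding the powers of $[\om]$ and using (\ref{final}), we get
$$
[\om]^d=d!,\qquad K\cdot[\om]^{d-1}=4\,(d-1)!,\qquad \beta\cdot[\om]^{d-1}=2(t+1)\,(d-1)!.
$$
The symplectic surface $S:=H_{d-1}$ is dual to $k_1\cdots k_{d-1}[\om]^{d-1}$, and its normal bundle in $P$ has first Chern class $(k_1+\dots+k_{d-1})[\om]_{|S}$. Therefore,
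\begin{align*}
-\chi(S)&=k_1\cdots k_{d-1}\,(d-1)!\,\big(4+d\,(k_1+\dots+k_{d-1})\big),\\
\beta\cdot S&=k_1\cdots k_{d-1}\,(d-1)!\;2(t+1).
\end{align*}
By lemma \ref{obstruction}, the first number is at least the second one. This means that $d\,(k_1+\dots+k_{d-1})\geq 2(t-1)$. \cqfd

\end{document}
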